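\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\lra}{\longrightarrow}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
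\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}

\title[Universality of moduli spaces of sheaves]{Universality of moduli spaces of sheaves on very general blowups of $\PP^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that the cohomology of moduli spaces of stable sheaves on rational surfaces is as complicated as that of arbitrary varieties. When the polarization is negative on the canonical class, the cohomology of a fine projective moduli space is known to be algebraic. We show that without this hypothesis, every simple Hodge structure of a smooth projective variety over a number field occurs, up to Tate twist, in a moduli space on a very general blowup of $\PP^2$. If the points may be special, the moduli spaces of rank two sheaves with canonical determinant already span the localized Grothendieck ring of all complex varieties. For very general points, non-algebraic cohomology appears as soon as there are ten of them. No interpolation conjecture is assumed.
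\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we ask how complicated a moduli space of stable sheaves on a rational surface can be. Coskun and Huizenga \cite{CH} discovered that on very general blowups of $\PP^2$ these spaces can be disconnected. Assuming the Segre--Harbourne--Gimigliano--Hirschowitz (SHGH) conjecture, they also produced arbitrarily many components of arbitrarily large dimension. We prove unconditionally that these moduli spaces are universal: their cohomology contains the Hodge structures of all smooth projective varieties over number fields.

Fix a very general sequence of points $p_1,p_2,\ldots$ in $\PP^2_\CC$, and let $X_n$ be the blowup at the first $n$. For a rational surface $X$ with canonical class $K$ and an ample class $A$, let $M_{X,A}(r,c_1,\chi)$ be the moduli space of $A$-semistable sheaves of rank $r>0$, first Chern class $c_1$, and Euler characteristic $\chi$. We call this space \emph{admissible} if $(r,c_1)$ is primitive in $\ZZ\oplus\Pic X$ and every $\mu_A$-semistable sheaf with these invariants is $\mu_A$-stable. Admissible spaces are projective and fine, so none of our results is caused by strictly semistable sheaves.

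Let $\LL$ be the class of the affine line, let $\cR=K_0(\mathrm{Var}_\CC)[\LL^{-1}]$ be the localized Grothendieck ring of varieties, and let $\widehat\cR$ be its completion with respect to dimension. Our first main result concerns very general points.

\begin{theorem}\label{thm-general}
Let $\cS\subset\widehat\cR$ be the closure of the $\ZZ[\LL^{\pm1}]$-linear span of the classes of the admissible moduli spaces on the surfaces $X_n$. Then $\cS$ contains $[Z_\CC]$ for every scheme $Z$ of finite type over $\QQ$.
\end{theorem}

The surfaces $X_n$ carry only countably many moduli spaces, so they cannot account for the Hodge structures of all complex varieties. When the points are allowed to be special, we obtain every complex variety, we need no completion, and it suffices to use the rank and determinant considered in \cite{CH}.

\begin{theorem}\label{thm-rank2}
As $X$ ranges over smooth projective rational surfaces, the classes of the admissible moduli spaces $M_{X,A}(2,K,\chi)$ span $\cR$ as a $\ZZ[\LL^{\pm1}]$-module.
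\end{theorem}

Say that a simple rational Hodge structure \emph{occurs} in a projective scheme $M$ if one of its Tate twists is a summand of $\gr^W H^i(M,\QQ)$ for some $i$. Since both theorems are about linear spans, they have the following consequence for individual moduli spaces.

\begin{corollary}\label{cor-hodge}
Let $V$ be a simple Hodge structure occurring in a smooth complex projective variety $Z$.
\begin{enumerate}
\item If $Z$ is defined over a number field, then $V$ occurs in an admissible moduli space on some $X_n$.
\item For any $Z$, the structure $V$ occurs in an admissible moduli space $M_{X,A}(2,K,\chi)$ on some rational surface.
\end{enumerate}
\end{corollary}

\begin{example}
The Fermat hypersurface of dimension $d$ and degree $d+2$ has a nonzero holomorphic $d$-form. Hence, for every $d$, some moduli space on a very general blowup of $\PP^2$ has a nonzero mixed Hodge number $h^{p,q}$ with $p-q=d$.
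\end{example}

The rank and the number of points in Theorem~\ref{thm-general} are unbounded, and we do not know whether a single surface suffices. We can, however, say exactly when the cohomology ceases to be algebraic.

\begin{theorem}\label{thm-ten}
Let $n\geq10$, and let $C$ be the cubic through $p_1,\ldots,p_9$. Then $H^1(C,\QQ)$ occurs in an admissible moduli space $M_{X_n,A}(2,K,1)$. Consequently, all admissible moduli spaces on $X_n$ have cohomology of Hodge--Tate type if and only if $n\leq9$.
\end{theorem}

Moduli spaces on rational surfaces are well understood when $K\cdot A<0$, which is automatic on $X_n$ for $n\le 9$. In that case an admissible moduli space is smooth, and its cohomology is generated by algebraic classes; see \cite{Beauville}, and \cite{Markman} for an integral version on Poisson surfaces. In rank two, G\"ottsche \cite{GottscheTheta,GottscheMotive} computed Hodge numbers and classes in the Grothendieck ring by crossing \emph{good} walls, on which the relevant $\Ext^2$ groups vanish \cite{EG,FQ}. For arbitrary polarizations, Aprodu, Costa, and Mir\'o-Roig \cite{ACM} showed that every component of a moduli space of stable rank two bundles on a rational surface is stably rational. The spaces described explicitly in \cite{CH} are disjoint unions of projective spaces and their blowups at points, so their cohomology is still algebraic.

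Our motivation comes from two predictions. Coskun and Woolf \cite{CW} conjectured that the Betti numbers of moduli spaces on a fixed polarized surface stabilize as $\chi\to-\infty$, and the examples of \cite{CH} were partly meant to probe the topology before this happens. For small $c_2$, Coskun, Huizenga, and Kopper \cite{CHK} suggested that moduli of sheaves on surfaces should satisfy some form of Vakil's Murphy's law \cite{Vakil}. Our theorems give a motivic form of Murphy's law on rational surfaces. They are modeled on the theorem of Belkale and Brosnan for graph hypersurfaces \cite{BB}, and like that theorem, Theorem~\ref{thm-general} rests on the universality of point--line configurations due to von Staudt and Mn\"ev \cite{Mnev}. We make no claim about singularity types.

The proofs use walls that are not good. By Serre duality, the jumping of an extension group at such a wall is measured by maps $V'\to V''\otimes K$, so counting extensions amounts to counting these maps. A similar use of Serre duality on curves appears in \cite{MS}. We arrange for the maps to encode either a configuration of points and lines or a prescribed linear series, and we isolate their contribution by taking alternating sums of moduli spaces. The wall-crossing formalism itself is standard; see \cite{MW,Yoshioka,Joyce}.

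\subsection*{Organization of the paper}
Section~\ref{sec-prelim} reviews stability, the Grothendieck ring, and the Hall algebra. In Section~\ref{sec-walls}, we approximate stacks of iterated extensions of line bundles by alternating sums of moduli spaces. In Section~\ref{sec-chains}, we relate these stacks to configurations of points and lines and prove Theorem~\ref{thm-general}. Section~\ref{sec-rank2} treats rank two and proves Theorem~\ref{thm-rank2} and Corollary~\ref{cor-hodge}. We close with the proof of Theorem~\ref{thm-ten} in Section~\ref{sec-ten}.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notation}
The ground field is $\CC$. All surfaces we construct are iterated blowups of $\PP^2$, and $H$ is the pullback of a line. On $X_n$, the exceptional curve over $p_i$ is $E_i$, and $E_S=\sum_{i\in S}E_i$ for a set $S$ of indices. The \emph{type} of a sheaf is the pair $(\rk,c_1)$. We write $\PP(W)$ for the space of lines in a vector space $W$.

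\subsection{Ample divisors}\label{ssec-ample}
Polarizations are ample $\QQ$-divisor classes. By Nagata's theorem for a square number of points \cite{Nagata}, the class $tH-\sum_{i=1}^{16}E_i$ is ample on $X_{16}$ for $t>4$. In particular, if
$$K_0=-3H+\sum_{i=1}^{16}E_i,\qquad A_0=\tfrac{16}{3}H-\sum_{i=1}^{16}E_i,$$
then $A_0$ is ample on $X_{16}$ and $A_0\cdot K_0=0$. So no nonzero multiple of $K_0$ is effective. For $n>16$ and any positive rational weights $w_i$, the class $A_0-\epsilon\sum_{i>16}w_iE_i$ is ample on $X_n$ for small $\epsilon>0$.

\subsection{Moduli spaces of sheaves}\label{ssec-moduli}
Our general reference is \cite{HL}. The slope of a torsion-free sheaf is $\mu_A=c_1\cdot A/\rk$. Jordan--H\"older factors are taken for slope stability and are torsion-free. The $\mu_A$-semistable sheaves with given invariants form a bounded family and satisfy the Bogomolov inequality $c_1^2-2\rk\ch_2\geq0$. Since $\Pic X$ is unimodular, an admissible moduli space has a universal family \cite[\S4.6]{HL}.

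Fix finitely many numerical invariants $\bv$. There is a constant $c$ with the following property: if $V$ has one of these invariants and is $\mu_A$-semistable for some $A$, and $V'$ is a Jordan--H\"older factor, then
$$\xi=\rk(V)c_1(V')-\rk(V')c_1(V)$$
is either zero or satisfies $-c\leq\xi^2<0$. The hyperplanes $\xi^\perp$ with $\xi\in\Pic X$ and $-c\le\xi^2<0$ will be called \emph{walls}. They are locally finite in the ample cone, and stability changes only at walls; see \cite[\S4.C]{HL} and \cite{MW}. If the type is primitive and $A$ is on no wall, the moduli space is admissible.

Let $A'$ be another polarization, and put $A_\epsilon=A+\epsilon A'$. For small rational $\epsilon>0$, the following hold for all sheaves $V$ with invariants $\bv$.
\begin{enumerate}
\item[(a)] If $V$ is $\mu_{A_\epsilon}$-semistable, then it is $\mu_A$-semistable.
\item[(b)] If $V$ is $\mu_A$-semistable and $0\ne V'\subset V$ has $\mu_{A_\epsilon}(V')\geq\mu_{A_\epsilon}(V)$, then $\mu_A(V')=\mu_A(V)$.
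\end{enumerate}
Statement (a) follows from local finiteness. For (b), boundedness gives a uniform upper bound for $\mu_{A'}(V')$, while $\mu_A(V')$ takes values in a discrete set.

\subsection{Classes of varieties and Hodge structures}
An element of $\cR$ has \emph{dimension at most $d$} if it is an integral combination of classes $[Y]\LL^{j}$ with $\dim Y+j\leq d$. We complete as $d\to-\infty$ to obtain $\widehat\cR$. The closed subgroup $\cS$ is a module over $\ZZ((\LL^{-1}))$, and every monic polynomial in $\LL$ is a unit of this ring. We often use that a morphism which is bijective on closed points gives an equality of classes.

\begin{lemma}\label{lem-hodge}
Let $Z$ be smooth and projective, and suppose that $[Z]$ lies in the closure of the $\ZZ[\LL^{\pm1}]$-span of the classes of some projective schemes $M_\alpha$. Then every simple Hodge structure $V$ occurring in $Z$ occurs in some $M_\alpha$.
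\end{lemma}

\begin{proof}
Let $m_{ij}(Y)$ be the multiplicity of $V(-j)$ in the semisimple Hodge structure $\gr^WH^i_c(Y,\QQ)$, and set $e_V(Y)=\sum(-1)^im_{ij}(Y)\LL^j$. This invariant is additive and $\LL$-linear. The weights of $H^i_c(Y)$ are at most $2\dim Y$, so it extends to a continuous map $\widehat\cR\to\ZZ((\LL^{-1}))$. For $Z$, all contributing degrees $i$ have the parity of the weight of $V$. Thus $e_V(Z)\neq0$, and some $e_V(M_\alpha)$ is nonzero.
\end{proof}

\subsection{The Hall algebra}
We use the motivic Hall algebra of coherent sheaves on $X$; see \cite{Joyce,Bridgeland}. It is spanned by families of sheaves over stacks of finite type with affine stabilizers. Classes are additive under stratification, and a morphism of families which is an equivalence on $\CC$-points gives an equality of classes. The product is associative, and $\alpha*\beta$ is the family of middle terms of exact sequences
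$$0\lra V'\lra V\lra V''\lra0$$
with $V'$ in $\alpha$ and $V''$ in $\beta$. We write $[\alpha,\beta]=\alpha*\beta-\beta*\alpha$, and $\int\alpha\in\widehat\cR$ for the class of the parameter stack. The fiber of $\alpha*\beta$ over $(V',V'')$ is the quotient stack $[\Ext^1(V'',V')/\Hom(V'',V')]$. Hence Serre duality gives
\begin{equation}\label{eq-hall}
\int\alpha*\beta=\int_{\alpha\times\beta}\LL^{-\chi(V'',V')+\hom(V',V''\otimes K)},
\end{equation}
where the right side is computed by stratifying according to the exponent. The same formula holds over any constructible part of $\alpha\times\beta$.

For a divisor $L$, let $\lambda(L)$ be the stack of sheaves isomorphic to $\OO(L)$. If $M$ is an admissible moduli space, the corresponding stack has class $[M]/(\LL-1)$.

\section{Wall-crossing and iterated extensions of line bundles}\label{sec-walls}

\subsection{Crossing one wall}
We first record the simplest case of wall-crossing. It requires no vanishing of $\Ext^2$.

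\begin{lemma}\label{lem-cross}
Let $\alpha\ne\beta$ be types with $\mu_A(\alpha)=\mu_A(\beta)$, and let $\bv$ have type $\alpha+\beta$. Assume that every strictly $\mu_A$-semistable sheaf with invariants $\bv$ has exactly two Jordan--H\"older factors, of types $\alpha$ and $\beta$. Let $A_\pm=A+\epsilon A'_\pm$, where $A'_\pm$ are ample, $\epsilon>0$ is small, and
$$\mu_{A_+}(\alpha)<\mu_{A_+}(\beta),\qquad\mu_{A_-}(\alpha)>\mu_{A_-}(\beta).$$
Then a sheaf $V$ with invariants $\bv$ is $\mu_A$-semistable if and only if either it is $\mu_{A_-}$-stable, or it is an extension
$$0\lra V_\alpha\lra V\lra V_\beta\lra0$$
of $\mu_A$-stable sheaves of the indicated types. The two cases are exclusive, and the subsheaf $V_\alpha$ is unique. The same holds for $A_+$ with $\alpha$ and $\beta$ exchanged.
\end{lemma}

\begin{proof}
Sheaves of the first kind are $\mu_A$-semistable by (a) of Section~\ref{ssec-moduli}. Those of the second kind are $\mu_A$-semistable and $\mu_{A_-}$-unstable. Suppose $V$ is $\mu_A$-semistable but not $\mu_{A_-}$-stable. By (b), a saturated subsheaf $V'$ violating $\mu_{A_-}$-stability has the same $A$-slope as $V$. Thus $V'$ and $V/V'$ are the two Jordan--H\"older factors, and comparing $A_-$-slopes shows that $V'$ has type $\alpha$. Finally, a nonzero map between $\mu_A$-stable sheaves of equal slope is an isomorphism in codimension one. So there are no nonzero maps from type $\alpha$ to type $\beta$, which gives uniqueness.
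\end{proof}

\subsection{Crossing several walls}
Let $L_1,\ldots,L_r$ be divisors on a rational surface $X$. We impose three conditions.
\begin{enumerate}
\item[(L1)] There is an ample class on which all the $L_j$ have the same degree.
\item[(L2)] The vectors $(1,L_j)$ form part of a basis of $\ZZ\oplus\Pic X$.
\end{enumerate}
By (L1) and the Hodge index theorem, $|x|^2=-x^2$ defines a Euclidean distance on the affine span of the $L_j$. Let $d_j$ be the diameter of $\{L_1,\ldots,L_j\}$, and let $h_j$ be the distance from $L_j$ to the affine span of $L_1,\ldots,L_{j-1}$.
\begin{enumerate}
\item[(L3)] For $2\leq j\leq r$, we have $h_j>r\,d_{j-1}$.
\end{enumerate}

\begin{proposition}\label{prop-commutator}
Assume {\rm(L1)--(L3)}, and put $\lambda_j=\lambda(L_j)$. Then the iterated commutator
$$[\lambda_r,[\lambda_{r-1},\ldots,[\lambda_2,\lambda_1]\ldots]]$$
is a signed sum of the stacks of $2^{r-1}$ admissible moduli spaces on $X$.
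\end{proposition}

\begin{proof}
For $e\geq0$, let $\bv_{j,e}$ have type $\beta_j=\sum_{i\leq j}(1,L_i)$ and Euler characteristic $e+\sum_{i\leq j}\chi(L_i)$. By the Bogomolov inequality, only finitely many $\bv_{j,e}$ are invariants of slope semistable sheaves, and we take walls with respect to these. Let $\delta_A(j,e)$ be the stack of $\mu_A$-stable sheaves with invariants $\bv_{j,e}$.

Set $\nu_j=\frac1j\sum_{i\leq j}L_i$ and
$$\Pi_j=\{A\in\Pic X\otimes\QQ: A\cdot(L_i-\nu_j)=0\text{ for all }i>j\}.$$
These spaces form a chain in which $\Pi_{j-1}$ is the hyperplane of $\Pi_j$ orthogonal to $\zeta_j=L_j-\nu_{j-1}$. The space $\Pi_1$ contains an ample class, and $\Pi_r$ is everything. Call an ample class \emph{general in $\Pi_j$} if it lies in $\Pi_j$ and every wall through it contains $\Pi_j$.

\emph{Step 1: Jordan--H\"older factors.} Let $j\geq2$, let $A$ be general in $\Pi_{j-1}$, and let $V$ be strictly $\mu_A$-semistable with invariants $\bv_{j,e}$. We claim that $V$ has exactly two factors, of types $(1,L_j)$ and $\beta_{j-1}$.

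Since $A$ is general, each factor $V'$ has type
$$a\beta_{j-1}+\sum_{i\geq j}c_i(1,L_i)$$
with rational coefficients, and these are integers by (L2). Consider the additive function $q=-2\ch_2(\,\cdot\otimes\OO(-\nu_{j-1}))$, where the twist is formal. The Bogomolov inequality reads
\begin{equation}\label{eq-bog}
q(V')\geq\frac1{\rk V'}\Bigl|\sum_{i\geq j}c_i(L_i-\nu_{j-1})\Bigr|^2\geq0.
\end{equation}
Since $e\geq0$, we have $q(V)\leq\sum_{i\leq j}|L_i-\nu_{j-1}|^2$. Using $|\zeta_j|\ge h_j$ and (L3), we get
$$q(V)\leq r\,d_j^2\qquad\text{and}\qquad q(V)\leq|\zeta_j|^2+r\,d_{j-1}^2<2|\zeta_j|^2.$$
If the largest index $i$ with $c_i\neq0$ exceeded $j$, then \eqref{eq-bog} would give $q(V')\geq h_i^2/r>r\,d_j^2$, which is impossible. So each factor has type $a\beta_{j-1}+c(1,L_j)$ and rank $a(j-1)+c$, and the sum of $c^2/\rk V'$ over the factors is less than $2$.

The coefficients $a$ add up to $1$ and there are at least two factors, so some factor has $a\leq0$. Any such factor has $c\geq\rk V'\geq1$, and therefore $c^2/\rk V'\geq c\geq1$. Hence there is exactly one such factor, and it has $c=\rk V'=1$ and $a=0$. The other factors have $a\geq1$, so there is only one of them. This proves the claim.

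\emph{Step 2: Induction.} For $A$ general in $\Pi_{j-1}$, choose perturbations $A_\pm$ as in Lemma~\ref{lem-cross}, for $\alpha=(1,L_j)$ and $\beta=\beta_{j-1}$, which are general in $\Pi_j$. This is possible because the walls are locally finite. Let $\lambda_{j,z}$ be the stack of sheaves $I_Z(L_j)$ with $Z$ of length $z$. Lemma~\ref{lem-cross} gives two decompositions of the stack of $\mu_A$-semistable sheaves, and comparing them yields
$$\delta_{A_+}(j,e)-\delta_{A_-}(j,e)=\sum_{z\geq0}[\lambda_{j,z},\delta_A(j-1,e+z)].$$
Starting from one class general in $\Pi_1$, we obtain in this way $2^{j-1}$ classes general in $\Pi_j$, each with a sign. Let $\Xi(j,e)$ be the corresponding signed sum of the $\delta_A(j,e)$. Then
$$\Xi(j,e)=\sum_{z\geq0}[\lambda_{j,z},\Xi(j-1,e+z)].$$
Now $\Xi(1,0)=\lambda_1$ and $\Xi(1,e)=0$ for $e>0$. By induction, $\Xi(j,e)=0$ for $e>0$ and $\Xi(j,0)=[\lambda_j,\Xi(j-1,0)]$. The classes general in $\Pi_r$ lie on no wall and $\beta_r$ is primitive, so the moduli spaces in $\Xi(r,0)$ are admissible.
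\end{proof}

When the canonical degrees of the $L_j$ increase rapidly, one term of the commutator dominates.

\begin{corollary}\label{cor-product}
Assume {\rm(L1)--(L3)}. Suppose also that $\ext^2(\OO(L_i),\OO(L_j))\leq1$ for all $i,j$, and that $K\cdot(L_j-L_i)\geq\gamma\geq0$ for $i<j$. Put $m=-\sum_{i<j}\chi(\OO(L_i),\OO(L_j))$. Then
$$\LL^{-m}\int\lambda_r*\cdots*\lambda_1$$
differs from a $\ZZ((\LL^{-1}))$-linear combination of classes of admissible moduli spaces on $X$ by an element of dimension at most $r^2-\gamma$.
\end{corollary}

\begin{proof}
The commutator equals $\lambda_r*\cdots*\lambda_1$ plus a signed sum of products $\lambda_{\sigma(r)}*\cdots*\lambda_{\sigma(1)}$ for permutations $\sigma\neq1$. Since $\ext^1$ is subadditive in exact sequences, such a product has dimension at most
$$\sum_{i<j}\ext^1(\OO(L_{\sigma(i)}),\OO(L_{\sigma(j)}))\leq r^2-\sum_{i<j}\chi(\OO(L_{\sigma(i)}),\OO(L_{\sigma(j)})).$$
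By Riemann--Roch, $\chi(\OO(L_j),\OO(L_i))-\chi(\OO(L_i),\OO(L_j))=K\cdot(L_j-L_i)$. Each inversion of $\sigma$ therefore lowers the right side by at least $\gamma$, and the dimension is at most $r^2+m-\gamma$.
\end{proof}

\section{Chains of bundles and configurations of points and lines}\label{sec-chains}

In this section, we prove Theorem~\ref{thm-general}. An iterated extension of three suitable line bundles records some points of a plane together with a flag. We stack up several such extensions, each twisted by roughly $K$ relative to the previous one. The maps in \eqref{eq-hall} then identify the planes, and we are left with one set of points and many flags.

\subsection{Bundles of rank three}
Let $W=\CC^3$, with its standard flag $0=W_0\subset W_1\subset W_2\subset W_3=W$ and stabilizer $B\subset GL(W)$. For $a=1,2,3$, let $\Omega_a=\PP(W_a)\setminus\PP(W_{a-1})$, an affine space of dimension $a-1$. Given lines $u=(u_i)_{i\in S}$ in $W$, where $S\subset\{1,\dots,n\}$, define a vector bundle on $X_n$ by
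$$F(u)=\ker\Bigl(W^*\otimes\OO\lra\bigoplus_{i\in S}u_i^*\otimes\OO_{E_i}\Bigr).$$

\begin{lemma}\label{lem-three}
Let $S=S_1\sqcup S_2\sqcup S_3$. Then $\lambda(-E_{S_3})*\lambda(-E_{S_2})*\lambda(-E_{S_1})$ is the class of the family $F(u)$ over the stack $\bigl[\prod_a\Omega_a^{S_a}/B\bigr]$.
\end{lemma}

\begin{proof}
Suppose $u_i\in\Omega_a$ for $i\in S_a$. The subsheaves $F(u)\cap(W_a^\perp\otimes\OO)$ filter $F(u)$. Near $E_i$, we can compute in a basis of $W$ which is adapted to the flag and contains a generator of $u_i$. This shows that the graded pieces, from the quotient down, are $\OO(-E_{S_1})$, $\OO(-E_{S_2})$, $\OO(-E_{S_3})$.

Conversely, let $F$ have such a filtration. Since $h^0(E_{S_a})=1$ and $h^1(E_{S_a})=0$, the space $H^0(F^*)$ has dimension three and carries a complete flag. The $S_a$ are disjoint, so the evaluation map $H^0(F^*)\otimes\OO\to F^*$ is injective with cokernel $\bigoplus_{i\in S}\OO_{E_i}(-1)$. Dualizing exhibits $F$ as the kernel of a surjection $H^0(F^*)^*\otimes\OO\to\bigoplus\OO_{E_i}$, that is, as a bundle $F(u)$. The two constructions are inverse equivalences on $\CC$-points.
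\end{proof}

\subsection{Chains}
Fix $k\geq1$ and disjoint finite sets $P,Q_1,\ldots,Q_{k-1}$. Put $Q_0=Q_k=\emptyset$ and $P_t=P\cup Q_{t-1}\cup Q_t$. For $1\leq t\leq k$ and $i\in P_t$, choose a \emph{position} $a(t,i)\in\{1,2,3\}$. Let $\cC$ be the variety of tuples
$$u^t_i\in\Omega_{a(t,i)}\quad(1\leq t\leq k,\ i\in P_t),\qquad\psi_t\in\End W\quad(1\leq t<k)$$
such that
\begin{equation}\label{eq-chain}
\psi_t(u_i^t)\subset u_i^{t+1}\qquad\text{for all }i\in P\cup Q_t.
\end{equation}

\begin{proposition}\label{prop-chain}
The class $[\cC]$ lies in $\cS$.
\end{proposition}

\begin{proof}
\emph{Step 1: The line bundles.} Let $r=3k$, and identify $j\in\{1,\ldots,r\}$ with the pair $(t,a)$ such that $j=3(t-1)+a$ and $1\le a\le 3$. Choose further disjoint sets $R_1,\ldots,R_r$, of sizes $b_j\geq1$ to be specified. Identify the union of $P$, the $Q_t$, and the $R_j$ with $\{17,\ldots,n\}$, and work on $X_n$. Define
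$$N_1=0,\qquad N_{t+1}=N_t+K_0+E_P+E_{Q_t},$$
and for $j=(t,a)$ set
$$S_j=R_j\cup\{i\in P_t:a(t,i)=a\},\qquad L_j=N_t-E_{S_j}.$$
The curves $E_i$ with $i\in R_j$ appear in $L_j$ and in no other of these divisors. This gives (L2).

We have $A_0\cdot L_j=0$ for all $j$. In the ample class $A_0-\epsilon\sum w_iE_i$, take $w_i=1$ on $P$ and on the $Q_t$. The total weight on $R_j$ affects only the degree of $L_j$, and we can choose these totals to be positive and to make all the degrees equal. This gives (L1).

Next, $h_j^2\geq b_j$, while $d_{j-1}$ depends only on $b_1,\ldots,b_{j-1}$. Moreover, $K\cdot L_j-b_j$ does not depend on any of the $b_i$. So, given $\gamma\geq0$, we may choose $b_1\ll b_2\ll\cdots\ll b_r$ such that (L3) holds and $K\cdot(L_j-L_i)\geq\gamma$ for $i<j$.

Finally, let $i=(s,a')$ and $j=(t,a)$. The pushforward of $K+L_i-L_j$ to $X_{16}$ is $(1+s-t)K_0$. By Section~\ref{ssec-ample},
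\begin{equation}\label{eq-ext2}
\ext^2(\OO(L_i),\OO(L_j))=h^0(K+L_i-L_j)\ \text{ is }\ \begin{cases}0&\text{if }t\neq s+1,\\ \text{at most }1&\text{if }t=s+1.\end{cases}
\end{equation}
Thus Corollary~\ref{cor-product} applies.

\emph{Step 2: The maps between consecutive bundles.} Let $\Phi_t=\lambda_{3t}*\lambda_{3t-1}*\lambda_{3t-2}$. By Lemma~\ref{lem-three}, it parameterizes the bundles $V_t=F(u^t)(N_t)$, where $u^t_i\in\Omega_a$ for $i\in S_{(t,a)}$. We have $K+N_t-N_{t+1}=E_{J_t}$, where $J_t$ consists of the indices $i>16$ outside $P\cup Q_t$. Hence
$$\Hom(V_{t+1},V_t\otimes K)=\Hom\bigl(F(u^{t+1}),F(u^t)(E_{J_t})\bigr).$$
Away from the exceptional curves, such a map is a matrix of regular functions on the complement of a finite set in $\PP^2$. It is therefore constant, say the transpose of $\psi_t\in\End W$. Along $E_i$ with $i\leq16$ or $i\in J_t$, the source is contained in $W^*\otimes\OO$ and the target contains $W^*\otimes\OO$, so every constant matrix is regular. Along $E_i$ with $i\in P\cup Q_t$, regularity is exactly the condition $\psi_t(u^t_i)\subset u_i^{t+1}$. Thus $\Hom(V_{t+1},V_t\otimes K)$ is the space of solutions $\psi_t$ of \eqref{eq-chain}.

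\emph{Step 3: The integral.} A member $U$ of $\Phi_t*\cdots*\Phi_1$ contains $V_t$, and $U/V_t$ is filtered by $V_1,\ldots,V_{t-1}$. By \eqref{eq-ext2},
$$\Hom(V_{t+1},U\otimes K)=\Hom(V_{t+1},V_t\otimes K).$$
This space does not depend on the extension classes defining $U$. Repeated use of \eqref{eq-hall} therefore gives
\begin{align*}
\int\Phi_k*\cdots*\Phi_1
&=\LL^{-\sum_{s<t}\chi(V_s,V_t)}\int_{\Phi_1\times\cdots\times\Phi_k}\ \prod_{t<k}\LL^{\hom(V_{t+1},V_t\otimes K)}\\
&=\LL^{-\sum_{s<t}\chi(V_s,V_t)+\sum_{t,a}(a-1)b_{(t,a)}}\,\frac{[\cC]}{[B]^k}.
\end{align*}
In the second line we used Step 2, and the fact that the lines indexed by $R_{(t,a)}$ move freely in $\Omega_a$.

For disjoint sets $S$ and $S'$, we have $\chi(\OO(-E_{S}),\OO(-E_{S'}))=1-|S'|$. So the integer $m$ of Corollary~\ref{cor-product} is
$$m=-\sum_{s<t}\chi(V_s,V_t)+\sum_{t,a}(a-1)\bigl(|S_{(t,a)}|-1\bigr).$$
Since $|S_j|-b_j$ is independent of the $b_i$, we conclude that
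$$\LL^{-m}\int\lambda_r*\cdots*\lambda_1=\LL^{c}\,[\cC]/[B]^k$$
for an integer $c$ independent of the $b_i$. By Corollary~\ref{cor-product}, this fixed element lies in $\cS$ up to an error of dimension at most $r^2-\gamma$. As $\gamma$ is arbitrary and $\cS$ is closed, it lies in $\cS$. Finally, $\LL^c/[B]^k$ is a unit of $\ZZ((\LL^{-1}))$.
\end{proof}

\subsection{Incidence varieties}
By an \emph{incidence variety} we mean a locally closed subset of $\PP(W)^P\times\PP(W^*)^k$, the space of points $u_i$ and lines $\ell_t$ in the plane $\PP(W)$, defined by conditions $u_i\in\ell_t$ for some pairs $(i,t)$ and $u_i\notin\ell_t$ for some others.

\begin{proposition}\label{prop-incidence}
The class of every incidence variety lies in $\cS$.
\end{proposition}

\begin{proof}
Fix the positions $a(t,i)$ for $i\in P$, and let $\cC_0$ be the variety $\cC$ with all $Q_t$ empty. If $\psi\in\End W$ has a kernel of dimension $d$, then the variety of pairs of lines $(u,u')$ in $W$ with $\psi(u)\subset u'$ has class
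$$\kappa_d=[\PP^2]+[\PP^{d-1}](\LL^2+\LL),$$
where $\PP^{-1}$ is empty. Take $Q_t$ of size $m_t$, and add up the classes $[\cC]$ over all choices of positions for the elements of the $Q_t$. Proposition~\ref{prop-chain} gives
$$\int_{\cC_0}\ \prod_{t<k}\bigl(\kappa_{\dim\ker\psi_t}\bigr)^{m_t}\in\cS\qquad\text{for all }m_1,\ldots,m_{k-1}\geq0.$$
The differences $\kappa_d-\kappa_0$ for $d\geq1$ are monic, so the polynomial $f(x)=\prod_{d=1}^3(x-\kappa_d)/(\kappa_0-\kappa_d)$ has coefficients in $\ZZ((\LL^{-1}))$. It follows that $\int_{\cC_0}\prod_tf(\kappa_{\dim\ker\psi_t})$ lies in $\cS$. This is the class of the open set $\cC_0^\times$ on which every $\psi_t$ is invertible.

Let $\mathrm{Fl}$ be the flag variety of $W$. Let $\Sigma\subset\PP(W)^P\times\mathrm{Fl}^k$ be the locus where $u_i$ has position $a(t,i)$ relative to the $t$th flag, for all $i$ and $t$. On $\cC_0^\times$, put $g_t=\psi_{t-1}\cdots\psi_1$, so that $u_i^t=g_tu_i^1$. The points $u^1_i$ and the flags $g_t^{-1}W_\bullet$ exhibit $\cC_0^\times$ as a $B^{k-1}$-torsor over the fiber of $\Sigma$ on which the first flag is standard. Since $B$-torsors are Zariski locally trivial,
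$$[\mathrm{Fl}]\,[\cC_0^\times]=[B]^{k-1}[\Sigma].$$
Therefore $[\Sigma]\in\cS$.

The point $u_i$ lies on the line of the $t$th flag exactly when $a(t,i)\leq2$. Summing over the positions compatible with a given incidence variety $I$ gives $(\LL+1)^k[I]\in\cS$, and hence $[I]\in\cS$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-general}]
By additivity, we may assume that $Z$ is affine and given by equations $f_\alpha=g_\alpha$, where $f_\alpha$ and $g_\alpha$ have nonnegative integer coefficients. We recall von Staudt's construction of an incidence variety $I$ with $[I]=[PGL_3][Z_\CC]$.

Begin with four points and six lines, with the incidences and nonincidences of a complete quadrangle. The group $PGL_3$ acts simply transitively on these. Normalize the points to be $(0,0)$, $(1,1)$, and the points at infinity on the two axes. For each coordinate $x$ of $Z$, add a point $(x,0)$, required to be on the horizontal axis and off the line at infinity.

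We may now add the line through two points that are always distinct, or the intersection of two lines that are always distinct. Such a step does not change the set of configurations. In particular, we can draw horizontal and vertical lines through affine points, and so use the diagonal to pass between $(x,0)$, $(0,x)$, and $(1,x)$. The line through the origin and $(1,x)$ determines the point at infinity of slope $x$. The line joining this point to $(0,z)$ meets the vertical line through $(y,0)$ at $(y,xy+z)$, from which we get $(xy+z,0)$. Repeating this, we construct all the points $(f_\alpha,0)$ and $(g_\alpha,0)$. Finally, we require $(f_\alpha,0)$ to lie on the vertical line through $(g_\alpha,0)$.

We obtain a bijective morphism $PGL_3\times Z_\CC\to I$. Since $[PGL_3]$ is monic in $\LL$, Proposition~\ref{prop-incidence} gives $[Z_\CC]\in\cS$.
\end{proof}

\begin{remark}
Only the first sixteen points need to be very general; the others need only be distinct. The polarizations can also be taken arbitrarily close to the pullback of $A_0$, which is orthogonal to $K$. Thus universality holds arbitrarily close to the region $K\cdot A<0$.
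\end{remark}

\section{Rank two sheaves with canonical determinant}\label{sec-rank2}

In this section, $\cN\subset\cR$ is the $\ZZ[\LL^{\pm1}]$-span of the classes of the admissible spaces $M_{X,A}(2,K,\chi)$ on rational surfaces. For $a\in\ZZ$, let $\langle a\rangle$ be the Laurent polynomial $(\LL^a-1)/(\LL-1)$. Then $\langle a\rangle=[\PP^{a-1}]$ for $a\geq0$, and
\begin{equation}\label{eq-q}
\langle a+h\rangle=\langle a\rangle+\LL^a\langle h\rangle.
\end{equation}

\subsection{The wall-crossing formula}
Let $\cH_\ell$ be the space of pairs $(Z,Z')$ of zero-dimensional subschemes of $X$ of total length $\ell$. Since $X$ is rational, G\"ottsche's formula for the class of a Hilbert scheme \cite{GottscheMotive} gives $[\cH_\ell]\in\ZZ[\LL]$. For a divisor $D$, set
$$\cI_\ell(2D)=\{(Z,Z',[s])\in\cH_\ell\times|2D|: s\cdot I_{Z'}\subset I_Z(2D)\}.$$
This is a union of the nested Hilbert schemes of \cite{GSY}. The next formula extends G\"ottsche's formula for good walls \cite[Proposition 6.1]{GottscheMotive}.

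\begin{proposition}\label{prop-rank2}
Let $2D$ be effective or zero, let $\ell\geq0$, and put $\zeta=2D-K$. Assume that $\zeta$ is primitive, that $\zeta^2<-\ell/2$, and that some nef class is negative on $\zeta$. Then there are admissible spaces $M_\pm=M_{X,A_\pm}(2,K,2\chi(D)-\ell)$ with
$$[M_+]-[M_-]=\LL^a[\cI_\ell(2D)]+(\langle a\rangle-\langle b\rangle)[\cH_\ell],$$
where $a=\ell-\chi(2D)$ and $b=\ell-\chi(2D-K)$.
\end{proposition}

\begin{proof}
Since $H\cdot\zeta>0$, the hyperplane $\zeta^\perp$ meets the ample cone. Choose an ample $A\in\zeta^\perp$ on no other wall. The Jordan--H\"older factors of a strictly $\mu_A$-semistable sheaf have the form $I_Z(D')$ and $I_{Z'}(K-D')$, where $2D'-K=c\,\zeta$. As $\zeta$ is primitive and congruent to $K$ modulo $2$, the number $c$ is an odd integer. By Riemann--Roch, the total length of $Z$ and $Z'$ is $\ell+(c^2-1)\zeta^2/4$. This is negative if $|c|\geq3$. So Lemma~\ref{lem-cross} applies with $\alpha=(1,K-D)$ and $\beta=(1,D)$. We take $A_\pm$ on no wall. The type $(2,K)$ is primitive, so $M_\pm$ are admissible.

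Let $P_+$ parameterize the nonsplit extensions
$$0\lra I_{Z'}(K-D)\lra V\lra I_Z(D)\lra0$$
up to scale, with $(Z,Z')\in\cH_\ell$, and let $P_-$ parameterize the nonsplit extensions in the opposite order. These are disjoint unions of projective bundles over a sufficiently fine stratification of $\cH_\ell$, and they carry universal extensions. By Lemma~\ref{lem-cross}, each of $M_-\sqcup P_+$ and $M_+\sqcup P_-$ contains every $\mu_A$-semistable sheaf exactly once, except that both omit the direct sums $I_{Z'}(K-D)\oplus I_Z(D)$. The pairs of points representing isomorphic sheaves form a constructible set which projects bijectively to both spaces. Hence $[M_+]-[M_-]=[P_+]-[P_-]$.

There are no homomorphisms between the two factors in either direction. By Serre duality,
$$\ext^1(I_Z(D),I_{Z'}(K-D))=a+\hom(I_{Z'},I_Z(2D)).$$
Thus $[P_+]=\langle a\rangle[\cH_\ell]+\LL^a[\cI_\ell(2D)]$ by \eqref{eq-q}. In the opposite order, $\Ext^2$ is dual to a subspace of $H^0(2K-2D)=0$, so $[P_-]=\langle b\rangle[\cH_\ell]$.
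\end{proof}

\begin{corollary}\label{cor-nested}
We have $1\in\cN$, and $[\cI_\ell(2D)]\in\cN$ whenever Proposition~\ref{prop-rank2} applies.
\end{corollary}

\begin{proof}
Take $D=0$ and $\ell=0$ on $X_n$ with $n\geq16$. The nef class $4H-\sum_{i\le16}E_i$ is positive on $K$, and the proposition gives $[M_-]-[M_+]=[\PP^{n-11}]$. Comparing $n=16$ with $n=17$ shows that $\LL^6\in\cN$, so $1\in\cN$. The second statement follows.
\end{proof}

\subsection{Interpolation at special points}
We next show that by assigning base points in special position, we can prescribe the restriction of a complete linear series to disjoint curves. Let $T_1,\ldots,T_N$ be copies of $\PP^1$, and let
$$W\subset\bigoplus_{i=1}^NH^0(T_i,\OO(2))$$
now denote any subspace which surjects onto each summand.

\begin{lemma}\label{lem-interpolation}
There are a rational surface $X$, a divisor $D$, and embeddings of the $T_i$ in $X$ as disjoint curves with $T_i^2=-3$ and $D\cdot T_i=1$, with the following properties.
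\begin{enumerate}
\item Restriction to the $T_i$ identifies $H^0(2D)$ with $W$.
\item For every $J\subset\{1,\ldots,N\}$, the divisor $D_J=D+\sum_{i\in J}T_i$ satisfies $H^0(2D_J)=H^0(2D)$.
\item Proposition~\ref{prop-rank2} applies to every $D_J$ and every $\ell\leq N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Realize the $T_i$ as the exceptional curves on a blowup $Y$ of $\PP^2$ at $N$ points. Put $T=\sum T_i$ and $w=\dim W$. On each $T_i$, the kernel of $W\otimes\OO_T\to\OO_T(2)$ is $\OO(-1)^{2}\oplus\OO^{w-3}$. It is therefore isomorphic to the restriction of
$$\cK=\OO(-eH+T)^{2}\oplus\OO(-eH)^{w-3}.$$
Choose $e$ even and so large that $\cK^*(-T)$ is globally generated and has no $H^1$. Then the inclusion of this kernel extends to a map $\cK\to W\otimes\OO_Y$, and the extensions take all possible values at each point outside $T$. By the Kleiman--Bertini theorem, a general extension drops rank along a finite reduced set $S$, which is disjoint from $T$. The Hilbert--Burch theorem gives an exact sequence
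$$0\lra\cK\lra W\otimes\OO_Y\lra I_S(2D_0)\lra0,\qquad 2D_0=(w-1)eH-2T.$$
Since $H^0(\cK)=H^1(\cK)=0$, we get $H^0(I_S(2D_0))=W$. Its restriction to $T$ is the given one.

Over each $q\in S$, perform the three blowups that extract the divisor $G_q$ along which local coordinates at $q$ vanish to orders $2$ and $3$. A function vanishes at $q$ exactly when it vanishes to order at least $2$ along $G_q$. Also blow up two points on each $T_i$, and write $T_i$ from now on for the strict transform. On the resulting surface $X'$, let $D$ be the pullback of $D_0$ minus $\sum_qG_q$. Then (1) holds. Since $(2D+jT_i)\cdot T_i=2-3j<0$ for $j=1,2$, and the $T_i$ are disjoint, (2) holds too.

For (3), take a very ample class $H'$ on $X'$. Let $X$ be the blowup of the $c^2H'^2$ intersection points of two general members of $|cH'|$, with total exceptional divisor $E'$, and pull back $D$. These points miss the $T_i$, so (1) and (2) are preserved. The class $cH'-E'$ is nef, and
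$$(cH'-E')\cdot(2D_J-K)=cH'\cdot(2D_J-K_{X'})-c^2H'^2$$
is negative for $c\gg0$. Furthermore, $(2D_J-K)^2\to-\infty$ as $c\to\infty$. The class $2D_J-K$ is primitive because it has degree $1$ on each new exceptional curve.
\end{proof}

The schemes $\cI_\ell(2D)$ may be complicated. Inclusion--exclusion removes everything except the part lying on the $T_i$. For $I\subset\{1,\ldots,N\}$, set
$$Y_I=\Bigl\{(z,[s])\in\prod_{i\in I}T_i\times\PP(W): s(z_i)=0\text{ for all }i\in I\Bigr\}.$$

\begin{lemma}\label{lem-cluster}
The class $[Y_I]$ lies in $\cN$ for every $I$.
\end{lemma}

\begin{proof}
Put $\ell=|I|$, and let $t_i$ be an equation of $T_i$. By Lemma~\ref{lem-interpolation}(2), for $J\subset I$ we can view $\cI_\ell(2D_J)$ as the subset of $\cH_\ell\times\PP(W)$ on which $s\prod_{i\in J}t_i^2$ multiplies $I_{Z'}$ into $I_Z$. By Corollary~\ref{cor-nested},
$$\sum_{J\subset I}(-1)^{|J|}[\cI_\ell(2D_J)]\in\cN.$$
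Suppose $Z$ misses $T_i$ for some $i\in I$. Then $t_i$ is a unit near $Z$, so the conditions for $J$ and $J\cup\{i\}$ agree, and their contributions cancel. Otherwise, $Z$ meets $\ell$ disjoint curves. In that case $Z$ consists of one reduced point $z_i$ on each of them, $Z'$ is empty, and the condition for $J$ is that $s(z_i)=0$ for $i\in I\setminus J$. Thus the sum equals
$$\sum_{J\subset I}(-1)^{|J|}(\LL+1)^{|J|}[Y_{I\setminus J}],$$
and the lemma follows by induction on $|I|$.
\end{proof}

\subsection{Arbitrary varieties}
It remains to choose $W$.

\begin{proof}[Proof of Theorem~\ref{thm-rank2}]
We show by induction on dimension that the class of every variety lies in $\cN$. It suffices to treat an irreducible projective variety $Z$. After a Veronese embedding, we may assume that $Z\subset\PP(U^*)$ is nondegenerate and cut out by quadrics. Let $\Lambda\subset(\Sym^2U)^*$ be the annihilator of the quadrics containing $Z$. Elements of $\Lambda$ are symmetric bilinear forms on $U$, and the forms of rank one in $\PP(\Lambda)$ are exactly the squares of the points of $Z$.

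A form $\phi$ has rank at most one if and only if $\phi(x^2)\phi(y^2)=\phi(xy)^2$ for all $x,y\in U$. Choose finitely many pairs $(x_i,y_i)$ of nonzero vectors which suffice for this test and such that the $x_i^2$ span $\Sym^2U$. List each pair twice, and let $N$ be the length of the list. The maps
$$\phi\longmapsto\phi_i=\bigl(\phi(x_i^2),\phi(x_iy_i),\phi(y_i^2)\bigr)$$
embed $\Lambda$ in $(\CC^3)^N$. Identify the $i$th summand with $H^0(T_i,\OO(2))^*$, so that evaluation at a point $z_i=(\sigma:\tau)$ spans the line $\ell(z_i)=\CC\cdot(\sigma^2,\sigma\tau,\tau^2)$. Because of the repetitions, $\Lambda$ meets each summand trivially. Hence $W=\Lambda^\perp$ surjects onto each $H^0(T_i,\OO(2))$, and Lemma~\ref{lem-cluster} applies to $Y=Y_{\{1,\ldots,N\}}$.

For $z\in\prod T_i$, linear algebra gives
$$\dim\{s\in W:s(z_i)=0\text{ for all }i\}=w-N+\dim\Bigl(\Lambda\cap\bigoplus_i\ell(z_i)\Bigr).$$
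By \eqref{eq-q}, it follows that
$$[Y]=\langle w-N\rangle(\LL+1)^N+\LL^{w-N}[\widetilde Z],$$
where $\widetilde Z$ is the set of $(z,[\phi])\in\prod T_i\times\PP(\Lambda)$ with $\phi_i\in\ell(z_i)$ for all $i$. Therefore $[\widetilde Z]\in\cN$.

The image of $\widetilde Z$ in $\PP(\Lambda)$ is $Z$. Let $Z_c\subset Z$ be the locus where $x_i=y_i=0$ for exactly $c$ indices $i$. Over $Z_c$, the projection is piecewise trivial with fiber $(\PP^1)^c$. Thus
$$[\widetilde Z]=[Z]+\sum_{c\geq1}\bigl((\LL+1)^c-1\bigr)[Z_c].$$
Since $Z$ is nondegenerate, $\dim Z_c<\dim Z$ for $c\geq1$. By induction, $[Z]\in\cN$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-hodge}]
Part (2) follows from Theorem~\ref{thm-rank2} and Lemma~\ref{lem-hodge}. For (1), regard a model of $Z$ over a number field as a scheme over $\QQ$. Its base change to $\CC$ is smooth and projective and has $Z$ as a connected component. Now apply Theorem~\ref{thm-general} and Lemma~\ref{lem-hodge}.
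\end{proof}

\section{Moduli spaces for ten or more points}\label{sec-ten}

We return to very general points. Let $C\in|-K_{X_9}|$ be the cubic through $p_1,\ldots,p_9$. It is smooth, and $\OO_C(C)$ is a nontorsion line bundle of degree zero. Hence $|jC|=\{jC\}$ for all $j\geq1$. We will cross the wall defined by $D=C$, and we first check that it meets the ample cone.

\begin{lemma}\label{lem-nef}
There is a nef class on $X_{10}$ which is negative on $3C-E_{10}$.
\end{lemma}

\begin{proof}
Fix an ample divisor $L_0$ on $X_9$, and put $L=L_0+aC$ with $a>0$. Then $L$ is ample, $L\cdot C$ is independent of $a$, and $L^2\to\infty$ as $a\to\infty$. Let $\Gamma\subset X_9$ be an irreducible curve with multiplicity $\mu\geq1$ at the very general point $p_{10}$. Ein and Lazarsfeld \cite{EL} prove that $\Gamma^2\geq\mu(\mu-1)$.

If $\mu\geq2$, the Hodge index theorem gives $L\cdot\Gamma\geq\mu\sqrt{L^2/2}$. If $\mu=1$, then $\Gamma^2\geq0$ and $\Gamma$ is not proportional to $C$. The Hodge index theorem then gives $C\cdot\Gamma\geq1$, so $L\cdot\Gamma\geq a$. Thus, for any fixed $m>3L_0\cdot C$, the class $L-mE_{10}$ is nef when $a\gg0$. Its degree on $3C-E_{10}$ is $3L_0\cdot C-m<0$.
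\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-ten}]
On $X_n$ with $n\geq10$, take $D=C$ and $\ell=1$. The class
$$\zeta=2C-K=3C-E_{10}-\cdots-E_n$$
is primitive, has square $9-n\leq-1$, and is negative on the pullback of the nef class from Lemma~\ref{lem-nef}. We have $\chi(C)=\chi(2C)=1$ and $\chi(\zeta)=10-n$. In Proposition~\ref{prop-rank2}, this gives $a=0$, $b=n-9$, and Euler characteristic $1$.

The space $\cH_1$ consists of two copies of $X_n$. The unique section of $\OO(2C)$ imposes no condition when $Z$ is empty, and it imposes $Z\subset C$ when $Z$ is a point. So $[\cI_1(2C)]=[X_n]+[C]$, and
$$[M_{X_n,A_+}(2,K,1)]-[M_{X_n,A_-}(2,K,1)]=[C]+\bigl(1-2[\PP^{n-10}]\bigr)[X_n].$$
The last term is a polynomial in $\LL$. By Lemma~\ref{lem-hodge}, applied to these two moduli spaces and a point, $H^1(C,\QQ)$ occurs in one of the two.

If $n\leq9$, then $-K$ is effective, and the cohomology of every admissible moduli space is generated by algebraic classes \cite{Beauville,Markman}.
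\end{proof}

\end{document}
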